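\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{known}{Bae-Chen-Feldman's Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\Gsh}{\Gamma_{\rm shock}}
\newcommand{\Gso}{\Gamma_{\rm sonic}}
\newcommand{\Scut}{\Sigma_{\rm cut}}
\newcommand{\Sw}{\Sigma_{\rm wall}}
\newcommand{\Sax}{\Sigma_{\rm axis}}

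\begin{document}

\title[Detached shocks and uniqueness for flow past a ramp]
{Detached Shocks and Uniqueness\\ for Potential Flow past a Solid Ramp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the self-similar potential flow that arises when a uniform stream meets a solid ramp. Global solutions were known for supersonic streams and ramp angles below the detachment angle. We construct them in all the remaining cases: at the detachment angle, beyond it, and for sonic and subsonic streams. For all parameters we also prove that the solution is unique among flows with one shock and one pseudo-subsonic region, with no convexity or monotonicity assumption. The shock is always convex. It is attached to the tip exactly when a steady attached shock exists, and it is then of the weak type. The proofs are carried out in the velocity plane, where the sonic arcs collapse to points and a comparison principle holds.
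\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the unsteady flow produced by a uniform stream of gas that strikes a solid ramp or, by reflection, a symmetric wedge. If the stream is supersonic and the ramp angle $\theta_w$ is less than the detachment angle $\theta_d$, the shock polar offers two steady shocks attached to the tip, one weak and one strong. They merge at $\theta_w=\theta_d$. For larger angles, and for streams that are not supersonic, there is no steady attached shock; see Courant-Friedrichs \cite{CoF}.

Elling-Liu \cite{EL2} constructed self-similar potential flows that start from the uniform stream and develop the weak shock at the tip. They assumed that the flow behind this shock is supersonic, together with a technical condition. Bae-Chen-Feldman removed the technical condition in \cite{BCF1}, and reached all $\theta_w<\theta_d$ in \cite{BCF2}, using the techniques of Chen-Feldman \cite{CF}. Chen-Feldman-Xiang \cite{CFX1} proved that the shocks in these solutions are convex. In \cite{CFX2} they announced uniqueness for regular shock reflection in the class of convex shocks, by a continuity method, and it is remarked in \cite{BCF2} that the same method applies to the solutions constructed there. For the exclusion of strong shocks, see Elling \cite{E1} and \cite{BCF2}. When no steady attached shock exists, Elling-Liu observed numerically a detached shock that travels upstream. To our knowledge, its existence has not been proved. The detached shocks of Bae-Xiang \cite{BX} and Elling \cite{E2} are steady, and stand in front of blunt bodies.

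Our aim is to settle existence and uniqueness for every speed of the stream and every ramp angle (see \S3.2). We take the velocity as the independent variable. A linear problem in the velocity plane always produces a convex shock (see \S4.1), and this allows us to solve a uniformly elliptic approximation by the Schauder fixed point theorem (see \S4.2). We then bound the pseudo-Mach number independently of the approximation (see \S4.3). The sonic arc is not prescribed, but emerges in the limit (see \S4.4). Convexity and uniqueness follow from a winding number count and a comparison principle (see \S5).

Several ingredients come from earlier work. The hodograph form of the equation is classical, and was used for supersonic wave interactions by Li-Zheng \cite{LZ}. Univalence and a hodograph-type plane are central in Elling's work \cite{E2} on steady bow shocks. Cutting off the ellipticity and removing the cutoff afterwards is the strategy of \cite{CF}. The estimate in \S4.3 is modeled on the ellipticity principle of Elling-Liu \cite{EL1} and its version at shocks in \cite{EL2}.

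\section{Mathematical Formulation of the Problem}

Fix $\gamma\ge1$ and put $k=(\gamma-1)/2$. The density $\rho$ and the velocity potential $\Phi$ satisfy
\begin{equation}\label{euler}
\partial_t\rho+\nabla\cdot(\rho\nabla\Phi)=0,\qquad
\partial_t\Phi+\tfrac12|\nabla\Phi|^2+h(\rho)=\text{const},
\end{equation}
where $h=(\rho^{\gamma-1}-1)/(\gamma-1)$, with $h=\log\rho$ if $\gamma=1$. The sound speed is given by $c^2=\rho^{\gamma-1}=1+2kh$.

\begin{problem}[Initial-Boundary Value Problem]\label{p1}
Given $u_\infty>0$ and $\theta_w\in(0,\frac\pi2)$, solve \eqref{euler} in $\{x_2>\max(0,x_1\tan\theta_w)\}$, with the slip condition on the boundary and the data $(\rho,\Phi)=(1,u_\infty x_1)$ at $t=0$.
\end{problem}

We use the frame in which the incoming gas is at rest, rotated so that the ramp is horizontal. Set
\begin{gather*}
a=u_\infty\cos\theta_w,\qquad v=u_\infty\sin\theta_w,\qquad \omega=\tfrac\pi2-\theta_w,\\
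\nu(\theta)=(-\sin\theta,\cos\theta),\qquad \nu^\perp(\theta)=\nu'(\theta).
\end{gather*}
The tip moves with velocity $U=(-a,v)=u_\infty\nu(\omega)$. In the variable $\xi=\mathbf x/t$, the gas fills the convex sector $\Lambda$ with vertex $U$ bounded by the \emph{wall} $\{\xi_2=v,\ \xi_1\ge-a\}$ and the \emph{axis} $\{\lambda U:\lambda\ge1\}$. We seek $\Phi=-t\,w(\xi)$. Thus $w=\varphi_\infty-\varphi$ in the notation of \cite{BCF1}. The velocity is $V=-Dw$, and \eqref{euler} becomes
\begin{equation}\label{div}
\operatorname{div}\big(\rho(V-\xi)\big)+2\rho=0,\qquad h(\rho)=w+\xi\cdot V-\tfrac12|V|^2 .
\end{equation}
For smooth solutions this reads
\begin{equation}\label{nondiv}
(I-p\otimes p):D^2w=0,\qquad p:=(\xi-V)/c .
\end{equation}
The equation is elliptic where the pseudo-Mach number $M:=|p|$ is less than $1$. Define $\tau=\int_0^h dh'/c(h')$, so that $c=1+k\tau$.

Consider a shock next to the gas at rest, with unit normal $\nu$ pointing into that gas. Its speed is $\sigma=\xi\cdot\nu$. The Rankine-Hugoniot and entropy conditions state that, behind it,
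\[
w=0,\quad V=r\nu,\quad r>0,\quad \rho>1,\quad \rho(\sigma-r)=\sigma,\quad h=\sigma r-\tfrac12r^2 .
\]

\begin{lemma}\label{shock}
These relations determine $\sigma=\sigma(r)$, $\tau=T(r)$, and $m(r):=(\sigma-r)/c$ as smooth functions of $r>0$, with
\[
\sigma>\max(1,r),\qquad \sigma'>0,\qquad 0<m<\min(1,T'),\qquad mT'<1 .
\]
As $r\to0$, we have $\sigma\to1$, $m=1-\frac{1+k}2r+O(r^2)$, and $T'=1+O(r^2)$.
\end{lemma}

\begin{proof}
We have $r^2=2h\frac{\rho-1}{\rho+1}$, $\sigma=\frac{\rho r}{\rho-1}$, and $m^2=\frac{2h}{c^2(\rho^2-1)}$. Hence $r$ increases with $\rho$, and $m<1$ because $h\le c^2\log\rho$. Differentiating the relations gives
\[
T'=\frac{m(1+\rho)}{1+\rho m^2},\qquad r\sigma'=c\,(T'-m),\qquad 1-T'=\frac{(1-m)(1-\rho m)}{1+\rho m^2}.
\]
The inequalities follow, and the asymptotics come from expanding at $\rho=1$.
\end{proof}

The shock conditions can therefore be written as
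\begin{equation}\label{RH}
w=0,\qquad V=|V|\nu\neq0,\qquad \xi\cdot\nu=\sigma(|V|).
\end{equation}
Far from the tip, the wall drives the plane shock $\{\xi_2=\sigma_\cN\}$, where $\sigma_\cN=\sigma(v)$. Behind it,
\[
V=V_\cN:=(0,v),\qquad w=w_\cN:=v(\sigma_\cN-\xi_2),\qquad c=c_\cN .
\]
Since $\sigma_\cN-v=c_\cN m(v)<c_\cN$, this shock meets the circle $|\xi-V_\cN|=c_\cN$ at a point $P_2=(\xi_\cN,\sigma_\cN)$ with $\xi_\cN>0$. Let
\[
G_\cN=\{\xi_1>0,\ v<\xi_2<\sigma_\cN,\ |\xi-V_\cN|\ge c_\cN\},
\]
and let $\Gso^\cN$ be the closed circular arc that bounds it.

A steady shock attached to the tip, with normal $\nu(\theta)$, is the same thing as a zero of
\begin{equation}\label{gap}
d(\theta):=\sigma(v/\cos\theta)-U\cdot\nu(\theta),\qquad 0\le\theta\le\omega .
\end{equation}
Note that $d(0)>0$ and $d(\omega)>0$. The first zero has the smallest density, and is the weak shock. Put $\theta_d=0$ when $u_\infty\le1$. Then $d$ has a zero if and only if $\theta_w\le\theta_d$. So $d>0$ for $\theta_w>\theta_d$ and, by continuity, $d\ge0$ for $\theta_w=\theta_d$.

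\begin{definition}\label{adm}
A function $w\in C(\ol\Lambda)$ is an \emph{admissible solution} if the following hold.
\begin{itemize}
\item[(i)] There is a simple $C^1$ curve $\cS$ that starts at a point $P_0$ of the axis, lies otherwise in $\Lambda$, and ends with the half-line $\{\xi_2=\sigma_\cN,\ \xi_1\ge\xi_\cN\}$. Let $G$ be the part of $\Lambda$ between $\cS$ and the wall. Then $w=0$ in $\Lambda\setminus G$, $w\in C^1(\ol G)$, $\rho>0$ in $\ol G$, and \eqref{RH} holds on $\cS$.
\item[(ii)] $V_2=v$ on the wall. If $P_0\ne U$, then $V$ is parallel to $U$ on the segment $[U,P_0]$.
\item[(iii)] $G$ is the disjoint union of $G_\cN$, a bounded Jordan domain $\Omega$, and a possibly empty set $G_\cO$. In $G_\cN$, $w=w_\cN$. The set $G_\cO$ can be nonempty only if $P_0=U$. In that case $V$ is constant in $G_\cO$, which is bounded by segments of $\cS$ and of the wall issuing from $U$, and by an arc of the sonic circle of this constant state.
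\item[(iv)] $w\in C^3(\Omega)$ solves \eqref{nondiv}. We have $M<1$ in $\Omega$ and on the open segments of the wall and the axis that lie in $\partial\Omega$. The curve $\Gsh:=\cS\cap\partial\Omega$ is $C^2$ in its relative interior.
\end{itemize}
The shock is \emph{attached} if $P_0=U$, and \emph{detached} otherwise.
\end{definition}

Since $w$ is $C^1$ across the sonic arcs, an admissible solution is a weak solution of \eqref{div}, and it yields a self-similar entropy solution of Problem \ref{p1}. Thus it suffices to study the following problem.

\begin{problem}[Free Boundary Problem]\label{p2}
Find all admissible solutions.
\end{problem}

We now pass to the velocity plane. Where $D^2w$ is nonsingular, regard $L:=w+\xi\cdot V$ as a function of $V$, and let $H=D^2L$. Then
\begin{equation}\label{leg}
DL=\xi,\quad w=L-V\cdot DL,\quad h=L-\tfrac12|V|^2,\quad D\tau=p,\quad H=cD^2\tau+I+k\,p\otimes p .
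\end{equation}
Because $H=-(D^2w)^{-1}$, equation \eqref{nondiv} becomes $(I-p^\perp\otimes p^\perp):H=0$. Write $\bn=p/M$ and $\bt=\bn^\perp$, and let subscripts denote derivatives in these directions, frozen at the point considered. With $\mu=1-M^2$, the equation takes either of the forms
\begin{equation}\label{hod}
H_{\bn\bn}+\mu H_{\bt\bt}=0,\qquad
\tau_{\bn\bn}+\mu\tau_{\bt\bt}+\frac{f}{1+k\tau}=0,\qquad f:=1+\mu+kM^2 .
\end{equation}
The last term is nonincreasing in $\tau$, which is the source of the comparison principle. The slip conditions become homogeneous Neumann conditions for $\tau$ on straight lines, so $\tau$ extends across these lines by even reflection. In polar coordinates $V=r\nu(\theta)$, we have
\begin{equation}\label{chi}
\partial_r\Big(\frac Lr\Big)=-\frac w{r^2},\qquad
\partial_r\tau=\chi(r,\tau)-\frac{w}{rc},\qquad \chi(r,\tau):=\frac{h(\tau)-r^2/2}{r\,c(\tau)} .
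\end{equation}
Here $\chi(r,T(r))=m(r)$, and $\partial_\tau\chi=(1+kh+kr^2/2)/(rc^2)>0$. The velocity will range in the triangle
\[
\cT=\{r\nu(\theta):0\le\theta\le\omega,\ 0\le r\le v/\cos\theta\},
\]
whose vertices are $0$, $V_\cN$, and $U$.

Besides linear elliptic theory \cite{GT}, we use two classical facts.
\begin{itemize}
\item[(F1)] Let $u\in C^3$ be a non-affine solution of $A:D^2u=0$ in a plane domain, with $A\in C^1$ positive definite. Then $Du$ is an open discrete map with negative local degree. The degree is $-1$ exactly where $D^2u\ne0$, and there $\det D^2u<0$; see \cite{HW}. If the domain is a Jordan domain and $Du$ is continuous up to the boundary, the number of preimages of a point off the image of the boundary, with multiplicity, is minus the winding number of that image.
\item[(F2)] (Length-area inequality.) Let $g\ge0$, and let $C_\varrho$ be concentric circular arcs of radius $\varrho$, or their images under a bi-Lipschitz map. For small $t$, there is $\varrho\in(t,\sqrt t)$ with $(\int_{C_\varrho}g)^2\le C\|g\|^2_{L^2}/\log(1/t)$.
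\end{itemize}

\section{Results}

\subsection{Known Result}

The following is the existence theorem of \cite{BCF2}, translated to our frame. The solutions in \cite[Definition 2.24]{BCF2} satisfy Definition \ref{adm} and, in addition, certain monotonicity conditions.

\begin{known}
Let $\gamma\ge1$, $u_\infty>1$, and $0<\theta_w<\theta_d$. Then there is an admissible solution whose shock is attached and is the weak shock at the tip.
\end{known}

The main theorem of \cite{BCF1} is the case in which the state behind the weak shock is supersonic.

\subsection{New Results}

\begin{theorem}\label{t1}
Let $\gamma\ge1$, $u_\infty>0$, and $\theta_w\in(0,\frac\pi2)$ with $\theta_w\ge\theta_d$. Then there is an admissible solution with $G_\cO=\emptyset$. It satisfies $M<1$ in $\ol\Omega\setminus\Gso^\cN$. The function $w$ and the curve $\Gsh$ are $C^\infty$ in $\ol\Omega\setminus(\Gso^\cN\cup\{U\})$.
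\end{theorem}

\begin{theorem}\label{t2}
For any $\gamma\ge1$, $u_\infty>0$, and $\theta_w\in(0,\frac\pi2)$, there is at most one admissible solution. It has the following properties:
\begin{itemize}
\item[(i)] $G$ is convex, and $V$ maps $\Omega$ diffeomorphically onto a subdomain of $\cT$.
\item[(ii)] If $\theta_w\le\theta_d$, the shock is attached, and the state at the tip is the one behind the steady weak shock.
\item[(iii)] If $\theta_w>\theta_d$, the shock is detached and meets the axis orthogonally, and $V(U)=U$.
\end{itemize}
\end{theorem}

Theorems \ref{t1} and \ref{t2}, together with the theorem in \S3.1, cover the whole range of parameters.

\begin{theorem}\label{t3}
For every $\gamma\ge1$, $u_\infty>0$, and $\theta_w\in(0,\frac\pi2)$, Problem {\rm\ref{p2}} has exactly one solution. Its shock is attached if and only if $u_\infty>1$ and $\theta_w\le\theta_d$.
\end{theorem}

\begin{remark}
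In the frame of the ramp, the limit $t\to\infty$ at a fixed point corresponds to $\xi\to U$. So for $\theta_w>\theta_d$ the shock recedes at constant speed, and the flow converges locally to a state of rest. For $\theta_w=\theta_d$ it converges to the steady critical shock solution.
\end{remark}

\begin{remark}
The theorem in \S3.1 is used only for the existence part of Theorem \ref{t3} when $\theta_w<\theta_d$. Uniqueness is proved in the class of Definition \ref{adm}. We make no claim about arbitrary entropy solutions.
\end{remark}

\section{Proof of Theorem \ref{t1}}

In \S4.1--\S4.3 we assume that $d>0$ on $[0,\omega]$. Unless stated otherwise, constants depend only on $\gamma$, $v$, and a compact subset of $(0,\infty)$ containing $a$. In particular, they do not depend on $\min d$. Put $c_*=1+kT(u_\infty)$.

For $\eps\in(0,\frac14)$, choose a smooth function $\mu=\mu_\eps(M)$ such that
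\[
\mu=1-M^2\ \text{ if }M^2\le1-2\eps,\qquad \mu=\eps\ \text{ if }M\ge1,\qquad -2M\le\mu'\le0 .
\]
Then $\max(\eps,1-M^2)\le\mu\le\max(2\eps,1-M^2)$. Let $A_\eps(p)=\bn\otimes\bn+\mu\,\bt\otimes\bt$. For a function $R(\theta)<v/\cos\theta$, let
\[
\cD=\{r\nu(\theta):0<\theta<\omega,\ R(\theta)<r<v/\cos\theta\}.
\]
Its closed sides are $\Gamma=\{r=R\}$, $\Scut=\{\theta=0\}$, $\Sw=\{V_2=v\}$, and $\Sax=\{\theta=\omega\}$. Given $X\ge1$, consider
\begin{equation}\label{lin}
\begin{gathered}
A:D^2L=0\ \text{ in }\cD,\qquad L=V\cdot DL\ \text{ on }\Gamma,\\
\partial_1L=X\ \text{ on }\Scut,\qquad \partial_2L=v\ \text{ on }\Sw,\qquad DL\cdot\nu^\perp(\omega)=0\ \text{ on }\Sax .
\end{gathered}
\end{equation}
We define $\xi$, $w$, $h$, $\tau$, and $p$ from $L$ by \eqref{leg}, and put $s(\theta)=L(R(\theta)\nu(\theta))/R(\theta)$. The approximate problem is \eqref{lin} with $A=A_\eps(p)$ and $s=\sigma(R)$. Its solutions satisfy \eqref{hod} with $\mu=\mu_\eps$. In the $\xi$-plane, it describes the flow in $\{\xi_1<X\}$ with $V_1=0$ on the line $\xi_1=X$.

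\subsection{The Linear Problem and Its Convexity Property}

\begin{lemma}\label{linear}
Let $R$ be smooth, constant near $0$ and near $\omega$, and such that $0<r_0/2\le R<v/\cos\theta$. Let $A$ be smooth, with $\eps I\le A\le I$ and $A=I$ near $\partial\cT$. Then \eqref{lin} has a unique solution $L\in C^1(\ol\cD)\cap C^\infty(\ol\cD\setminus\{U\})$, and the following hold.
\begin{itemize}
\item[(i)] $U\cdot V<L\le C(\eps,X,r_0)$, and $w>0$ in $\ol\cD\setminus\Gamma$.
\item[(ii)] On $\Gamma$, $\xi=s\nu+s'\nu^\perp$ and $s+s''>0$. The map $\xi$ is a homeomorphism of $\ol\cD$ onto the closure of the convex set
\[
\Omega_s=\{\xi\in\Lambda:\ \xi_1<X,\ \ \xi\cdot\nu(\theta)<s(\theta)\text{ for all }\theta\in[0,\omega]\},
\]
taking sides to sides. Moreover, $|H|^2\le\frac2\eps|\det H|$.
\item[(iii)] $\|\xi\|_{C^\alpha(\ol\cD)}\le C$, where $\alpha>0$ and $C$ depend on $\eps$, $X$, $r_0$, the Lipschitz constant of $R$, and $\min(v/\cos\theta-R)$.
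\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: Solvability.} Let $L^0=vV_2+\beta(V_1)$, where $\beta$ is smooth, $\beta=XV_1$ near $0$, and $\beta=-aV_1$ for $V_1\le-\frac14r_0\sin\omega$. Then $L-L^0$ satisfies homogeneous Neumann conditions on the three straight sides. It is harmonic near $\Scut\cup\Sax$. Double $\cD$ across these two sides, and use the conformal coordinate $(V-U)^{\pi/(2\theta_w)}$ near $U$. This gives a smooth oblique derivative problem on a compact annulus with smooth boundary.

The condition $L-r\partial_rL=0$ on $\Gamma$ has the sign required by the maximum principle, since $\partial_r$ points into $\cD$. Schauder theory and the Fredholm alternative \cite[\S6.7]{GT} give a unique solution. It satisfies $DL-U=O(|V-U|^{\pi/\theta_w-1})$.

\emph{Step 2: Proof of {\rm(i)}.} For $n=2/\eps$ we have $A:D^2(-r^{-n})\le-nr^{-n-2}$. Hence $L^0+C_1-C_2r^{-n}$ is a supersolution if $C_2$ and then $C_1$ are large. This gives the upper bound.

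The function $L-U\cdot V$ has outer derivative $X+a>0$ on $\Scut$, and satisfies the homogeneous conditions on the other sides. By the strong maximum principle and Hopf's lemma, it is positive. In particular, $w(U)>0$ and $w(V_\cN)>0$.

Since $A:H=0$, the matrix $H$ is a linear function of $He$ for any vector $e\ne0$. Now $Dw=-HV$ and $A:D^2w=(V\cdot\nabla A):H$. Thus $w$ solves a linear elliptic equation with bounded coefficients and no zero-order term.

On a straight side, the boundary condition makes $H$ diagonal in the tangential-normal frame. The tangential component of $V$ is nonzero on the open side. So if the tangential derivative of $w$ vanishes there, then $H=0$ and $Dw=0$. By Hopf's lemma, $w$ has no minimum on an open straight side. As $w=0$ on $\Gamma$, we conclude that $w>0$ off $\Gamma$.

\emph{Step 3: Proof of {\rm(ii)}.} Hopf's lemma gives $H(\nu,\nu)<0$ on $\Gamma$, and hence $\det H<0$ there. Let $e=R'\nu+R\nu^\perp$ be the tangent to $\Gamma$. Since $w=0$ along $\Gamma$, we have $H(e,\nu)=0$, and therefore $H(e,e)>0$. Differentiating $s=\xi\cdot\nu$ gives $s'=\xi\cdot\nu^\perp$ and $He=(s+s'')\nu^\perp$. Thus
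\begin{equation}\label{curv}
R\,(s+s'')=H(e,e)>0 .
\end{equation}
So $\xi(\Gamma)$ is a convex arc from $(X,s(0))$ to $s(\omega)\nu(\omega)$, and $s>U\cdot\nu$ by (i).

The straight sides are mapped into the three lines that bound $\Omega_s$, and the corners are mapped to the corners. Off these lines, the winding number of $\xi(\partial\cD)$ is $-1$ in $\Omega_s$ and $0$ outside $\ol{\Omega_s}$. By (F1), $\xi$ is a diffeomorphism of $\cD$ onto $\Omega_s$. Hopf's lemma for the normal component of $\xi$ gives $H\ne0$ on the open straight sides, so $\xi$ is strictly monotone along them. Finally, $A:H=0$ implies that the moduli of the eigenvalues of $H$ have ratio at most $1/\eps$.

\emph{Step 4: Proof of {\rm(iii)}.} Identify $\cD$ with a square by a bi-Lipschitz map. Let $B_\varrho$ be its intersection with a small square of side $\varrho$. The boundary of $\xi(B_\varrho)$ consists of the image of the relative boundary of $B_\varrho$, of length $l(\varrho)$ say, and possibly of an arc of $\partial\Omega_s$. The exterior angles of $\Omega_s$ are at most $\pi/2$, so the tangent turns by less than $3\pi/4$ along this arc. Hence $\operatorname{diam}\xi(B_\varrho)\le Cl(\varrho)$. The energy $E(\varrho)=\int_{B_\varrho}|H|^2$ then satisfies
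\[
E(\varrho)\le\tfrac2\eps|\xi(B_\varrho)|\le C\,l(\varrho)^2\le C\varrho E'(\varrho).
\]
The set $\Omega_s$ is bounded by (i). Morrey's lemma now gives (iii).
\end{proof}

Since $U\cdot V\ge|V|^2$ in $\cT$, part (i) shows that $h>0$ and $c\ge1$.

\subsection{Lower Bound for the Shock Strength, and Approximate Solutions}

\begin{lemma}\label{barrier}
There are $r_0\in(0,v/2)$ and a function $\psi$ on $[r_0,u_\infty]$ such that $y=\psi'$ satisfies $-\frac12\le y<1$ and
\begin{gather*}
\psi\le T,\qquad \psi(r_0)=T(r_0),\qquad y(r_0)\ge m(r_0),\qquad y<0\ \text{ for }r\ge v,\\
y'+(1-y^2)y/r>-1/c_* .
\end{gather*}
\end{lemma}

\begin{proof}
Let $y=y_0-\eta r$, where $y_0=(1+r^2/\lambda^2)^{-1/2}$ and $\eta=\min(\frac1{4c_*},\frac1{2u_\infty})$. Since $y_0'+(1-y_0^2)y_0/r=0$, the left side of the differential inequality is at least $-3\eta$.

By Lemma \ref{shock}, $(T')^{-2}\le1+Cr^2$ on $(0,u_\infty]$. So we can fix $\lambda$ small enough that $y_0\le T'$ and $y_0(v)<\eta v$. Then $1-y\le r/4+r^2/(2\lambda^2)\le1-m$ for small $r$. Take such an $r$ as $r_0$, and let $\psi=T(r_0)+\int_{r_0}^ry$.
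\end{proof}

\begin{proposition}\label{approx}
For all $\eps\in(0,\frac14)$ and $X\ge1$, the approximate problem has a solution with $r_0\le R<v/\cos\theta$ and $L\in C^1(\ol\cD)$. Both $L$ and $\Gamma$ are smooth away from $\Scut\cup\{U\}$. The map $\xi:\ol\cD\to\ol{\Omega_s}$ is a homeomorphism taking sides to sides, $H$ is nonsingular in $\cD$ and on $\Gamma\setminus\Scut$, and \eqref{curv} holds. Moreover, $w\ge0$, $1\le c\le c_*$, and
\begin{equation}\label{pin}
v-C(\eps X)^{-1/2}\le R(0)<v .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: A truncated problem.} Fix a small $\varsigma>0$, and let $R_+=(1-\varsigma)v/\cos\theta$. For a function $s$, define
\[
R[s]=\sigma^{-1}\big(\max\{\sigma(r_0),\min\{s,\sigma(R_+)\}\}\big).
\]
By Lemma \ref{linear}(i)--(ii), the functions $s$ produced by \eqref{lin} satisfy $|s|+|s'|\le C_1$, where $C_1$ depends on $\eps$ and $X$ but not on $R$ or $A$. Let $\mathcal K\subset C([0,\omega])\times C(\cT)$ be the closed convex set of pairs $(s,A)$, where $s$ has supremum norm and Lipschitz constant at most $C_1$, and $A$ is symmetric with $\eps I\le A\le I$.

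For large $n$, mollify $R[s]$ and $A$ at scale $1/n$, and modify them within distance $O(1/n)$ of the boundary. This produces $R_n$ and $A_n$ as in Lemma \ref{linear}, which depend continuously on $(s,A)$. The functions $R_n$ are Lipschitz uniformly in $n$, and $R_n\le(1-\varsigma/2)v/\cos\theta$. Solve \eqref{lin} with these data. Map $(s,A)$ to the pair formed by the new function $s$ and the matrix $A_\eps(p)$, the latter extended to $\{r<R_n\}$ as a constant along rays.

This map is continuous from $\mathcal K$ to itself. By Lemma \ref{linear}(iii), its range lies in a compact set independent of $n$. So it has a fixed point, and we can let $n\to\infty$ along a subsequence. We obtain $L\in C^{1,\alpha}(\ol\cD)\cap W^{2,2}(\cD)$ solving \eqref{lin} with $A=A_\eps(p)$ and $R=R[s]$. It satisfies
\[
w\ge0,\qquad L\ge U\cdot V,\qquad \int_\cD|H|^2\le C(\eps,X).
\]
It is smooth in $\cD$ and, by reflection, up to the open sides $\Sw$ and $\Sax$.

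\emph{Step 2: The lower truncation is inactive.} We claim that $\tau\ge\psi(r)$. Suppose that $\tau-\psi$ has a negative minimum. At that point $c\le c_*$. We go through its possible locations.

In $\cD$, or on the open side $\Sax$ after reflection, we have $D\tau=D\psi$ and $D^2\tau\ge D^2\psi$. Also $\mu y\ge(1-y^2)y$ and $f\ge1$. Then \eqref{hod} gives $0\ge y'+(1-y^2)y/r+1/c_*$, which is false.

On $\Sw$, the outer derivative of $\tau-\psi$ is positive, because $y<0$. At $U$ we use the direction $\partial_r$ and $D\tau(U)=0$. On $\Scut\setminus\Gamma$, the outer derivative is $X/c>0$.

On $\Gamma$, if $R>r_0$, then $s\ge\sigma(R)$, so $\tau\ge T\ge\psi$. If $R=r_0$, then $\tau<T(r_0)$, and \eqref{chi} gives $\partial_r\tau<m(r_0)\le\psi'$. So the minimum is not on $\Gamma$ either, and the claim follows.

Consequently $\tau\ge T(r_0)$ wherever $R=r_0$ on $\Gamma$. Thus $s\ge\sigma(R)$ on $[0,\omega]$.

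\emph{Step 3: The upper truncation is inactive.} Suppose that $R(\theta_0)=R_+(\theta_0)$. Consider the circles centered at $(v/\cos\theta_0)\nu(\theta_0)$ with radii between $t=\varsigma u_\infty$ and $\sqrt t$. Each contains an arc that joins $\Sw$ to $\Gamma$ in $\cD$. By (F2), the image under $\xi$ of one such arc has length $o(1)$ as $\varsigma\to0$.

Let $R(\theta)\nu(\theta)$ be its endpoint on $\Gamma$. The other endpoint is mapped to a point $\zeta$ of the wall, and $\zeta\cdot\nu(\theta)\le U\cdot\nu(\theta)$. Hence
\[
\sigma(R(\theta))\le s(\theta)\le U\cdot\nu(\theta)+o(1).
\]
This means that $d(\theta_0)\le o(1)$, which is impossible for small $\varsigma$. Fixing such a $\varsigma$, we get $s=\sigma(R)$.

\emph{Step 4: Regularity.} Since $s'=\xi\cdot\nu^\perp$, we have $R\in C^{1,\alpha}$. In polar coordinates, the equation reads
\[
L_{\theta\theta}+rL_r=\beta_1w_r+\beta_2w_\theta,\qquad
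\beta_1=\frac{rA(\nu,\nu)}{A(\nu^\perp,\nu^\perp)},\quad \beta_2=\frac{2A(\nu,\nu^\perp)}{A(\nu^\perp,\nu^\perp)} .
\]
Applying $1-r\partial_r$ gives the elliptic equation in divergence form
\[
w_{\theta\theta}+rw_r=(1-r\partial_r)(\beta_1w_r+\beta_2w_\theta),\qquad w=0\ \text{ on }\Gamma .
\]
Its coefficients are H\"older continuous, so $w\in C^{1,\alpha}$ up to $\Gamma\setminus\Scut$; see \cite[\S8.11]{GT}. At $\Sax$ we reflect. As $Dw$ determines $H$, we obtain $L,R\in C^{2,\alpha}$, and smoothness follows by iteration.

The map $\xi$ is a nonconstant limit of uniformly quasiconformal homeomorphisms. Hence it is a quasiconformal homeomorphism onto $\Omega_s$, and it extends to a homeomorphism of the closures; see \cite{LV}. By (F1), $H$ is nonsingular in $\cD$. Hopf's lemma for $w\ge0$ gives $\det H<0$ and \eqref{curv} on $\Gamma\setminus\Scut$, as before. By \eqref{chi}, $L\le rs(\theta)\le r\sigma(r)$. So $\tau\le T(r)$ and $c\le c_*$.

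\emph{Step 5: Proof of \eqref{pin}.} The inverse map $V(\xi)$ satisfies $\int_{\Omega_s}|DV|^2\le\frac2\eps|\cT|$. The vertical sections of $\Omega_s$ over $0<\xi_1<X$ have length less than $\sigma_\cN-v$, and $V_2=v$ at their lower ends. So at the upper end $\xi$ of one of them, $|V|\ge V_2\ge v-C(\eps X)^{-1/2}$. Since $\xi_1>0$, we have
\[
\sigma(R(0))=s(0)\ge\xi_2\ge\xi\cdot\nu=\sigma(|V|).\qedhere
\]
\end{proof}

\subsection{Uniform Estimate of the Ellipticity}

From now on, $X=\eps^{-2}$. Let
\[
\ell(V)=(v-V_2)-V_1 .
\]
In $\cT$, we have $|V-V_\cN|\le\ell\le\sqrt2\,|V-V_\cN|$ and $\ell\le2u_\infty$.

\begin{proposition}\label{ell}
There is $\kappa>0$ with the following property. For every $\delta>0$ and all $\eps<\eps(\delta)$, the solution of Proposition {\rm\ref{approx}} satisfies $M\le e^{-\kappa\ell/2}$ in $\ol\cD\cap\{\ell\ge3\delta\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: Preliminary bounds.} On $\Sax$, $p=p_r\nu$, and $H(\nu,\nu)\le0$ because $\xi$ is monotone along this side. By \eqref{leg}, $p_r$ decreases from $m(R(\omega))$ to $0$ as $r$ increases.

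At a point where $\xi_1=0$, we have $v\le\xi_2\le\sigma_\cN$ and $h\ge v\xi_2-v^2/2-C\ell$. Hence
\[
M^2\le\frac{(\xi_2-v)^2}{1+2k(v\xi_2-v^2/2)}+C\ell\le m(v)^2+C\ell ,
\]
since the quotient increases with $\xi_2$. So there are $m_0<1$ and $\delta_0\in(0,u_\infty)$ such that
\begin{equation}\label{small}
M\le m_0\qquad\text{on }\ \Sax\cup\{\xi_1=0,\ \ell\le\delta_0\}.
\end{equation}
The set $\Omega_s\cap\{\xi_1\le0\}$ is uniformly bounded, because $s\le\sigma(u_\infty)$. Thus $M\le C_0$ there, with $C_0\ge1$.

\emph{Step 2: The auxiliary function.} We may assume that $\delta\le\delta_0/2$. Put $b(\ell)=\kappa\big(\ell-\frac{\delta^2}{\ell-\delta}\big)$ for $\ell>\delta$, and
\[
Z=\begin{cases}\log M+b(\ell)&\text{if }\xi_1\ge0,\ \ell>\delta,\\
\log M+b(\max(\ell,\delta_0))&\text{if }\xi_1<0.\end{cases}
\]
Since $b\ge\kappa\ell/2$ for $\ell\ge3\delta$, it suffices to prove that $Z\le0$. We choose $\kappa$ small, independently of $\delta$, and then $\eps$ small.

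Suppose that $\sup Z>0$. By \eqref{pin}, $\Scut\subset\{\ell<\delta\}$. For small $\kappa$, $Z$ is negative near the set in \eqref{small}, which contains its discontinuities. So $Z$ has a positive maximum at a point $V^*$ outside this set and outside $\Scut$.

If $\xi_1<0$ and $\ell\le\delta_0$ at $V^*$, let $B$ be the constant $b(\delta_0)$. Otherwise let $B=b(\ell)$. In both cases, $\log M+B$ has a positive local maximum at $V^*$. At this point, put
\[
F=\frac f{cM},\qquad W=F+|DB| .
\]
We have $M\ge e^{-B}\ge e^{-2\kappa u_\infty}$ and $1-M^2\le2B$, so that
\begin{equation}\label{mu}
\mu\le\max(2\eps,4\kappa u_\infty).
\end{equation}
There are two cases.

\emph{Case I: $M\ge1$ and $\xi_1\ge0$.} Then $\mu=\eps$ and $\mu'=0$. Both components of $p=(\xi-V)/c$ are nonnegative, and $DB=-b'(\ell)(1,1)$. Hence $-B_\bn\ge|DB|/\sqrt2$. Also $|D^2B|\le C(\kappa,\delta)|DB|^2$.

\emph{Case II: $M<1$ or $\xi_1<0$.} Then $F\ge1/(c_*C_0)$. Either $B$ is constant, or $b(\ell)>0$. In the latter event $\ell-\delta>\max(\ell/3,\delta/2)$, so
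\[
|DB|\le C\kappa,\qquad |D^2B|\le C\kappa/\ell,\qquad \mu\le\max(2\eps,2\kappa\ell).
\]
Therefore $|DB|\le F/8$ and $\mu|D^2B|\le C\kappa^2+C\eps/\delta$.

In both cases, our choice of $\kappa$ and $\eps$ gives
\begin{equation}\label{second}
\mu|D^2B|\le W^2/8 .
\end{equation}

\emph{Step 3: $V^*$ is not in $\cD\cup\Sw$.} On $\Sw$ we have $\partial_2M=0$. If $B=b(\ell)$, then $\partial_2B<0$, so there is no maximum on $\Sw$. If $B$ is constant, we reflect. It remains to treat an interior maximum.

Let $\mathcal L=\partial_{\bn\bn}+\mu\partial_{\bt\bt}$ and $Y=-\mu\tau_{\bt\bt}=M_\bn+f/c$. Differentiating \eqref{hod} in the direction $\bn$ gives
\[
\mathcal L\tau_\bn=-\mu'M_\bn\tau_{\bt\bt}-\frac{2(1-\mu)M_\bt^2}{M}-\frac{f'M_\bn}c+\frac{kfM}{c^2},\qquad f'=\mu'+2kM .
\]
Also $\mathcal LM=\mathcal L\tau_\bn+(M_\bt^2+\mu\tau_{\bt\bt}^2)/M$. Consequently,
\[
\mathcal L\log M=\frac{Y(Y+M\mu'M_\bn)}{\mu M^2}-\frac{M_\bn^2+(1-\mu)M_\bt^2}{M^2}-\frac{f'M_\bn}{cM}+\frac{kf}{c^2}.
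\]
At $V^*$ we have $DM=-M\,DB$ and $\mathcal L\log M\le|D^2B|$. Since $|f'|\le2f/M$, it follows that
\[
(F-B_\bn)\big(F-(1+M\mu')B_\bn\big)\le\mu W^2+\mu|D^2B| .
\]
In Case I, the left side is at least $W^2/2$. In Case II, $|M\mu'|\le2$, so it is at least $\frac78\cdot\frac58F^2\ge W^2/4$. This contradicts \eqref{mu} and \eqref{second}.

\emph{Step 4: $V^*$ is not on $\Gamma$.} On $\Gamma$, $\tau=T(r)$ and $p\cdot\nu=m$. So $N=T'\nu-p$ is normal to $\Gamma$. It points inward, because $N\cdot\nu=T'-m>0$. Now $mT'$ is bounded away from $1$ on $[r_0,u_\infty]$, and $M\ge e^{-2\kappa u_\infty}$. Hence, for small $\kappa$,
\[
-\frac{\bn\cdot N}{|N|}\ge\frac{M^2-mT'}{M(M+T')}\ge c_1>0 .
\]
Thus $\bn$ points outward, and the unit tangent $e$ to $\Gamma$ satisfies $|e\cdot\bt|\ge c_1$.

At $V^*$, the derivative of $\log M+B$ is zero in the direction $e$ and nonnegative in the direction $\bn$. By \eqref{leg},
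\[
H\bn=cM\,D\log M+(1+kM^2)\bn,\qquad f/2\le1+kM^2\le f .
\]
In both Cases I and II, this gives
\[
|H(\bn,e)|\le cMW,\qquad H_{\bn\bn}\ge cM(F/2-B_\bn)\ge cMW/3 .
\]
Using \eqref{curv} and $H_{\bt\bt}=-H_{\bn\bn}/\mu$, we obtain
\[
0<H(e,e)=2(e\cdot\bn)H(\bn,e)-(e\cdot\bn)^2H_{\bn\bn}+(e\cdot\bt)^2H_{\bt\bt}
\le cMW\Big(2-\frac{c_1^2}{3\mu}\Big).
\]
This contradicts \eqref{mu}.
\end{proof}

\subsection{Passage to the Limit}

Now assume only that $d\ge0$. Keep $v$ fixed, and take $a_j\uparrow a$ with $a_j<a$. The function \eqref{gap} for $a_j$ is positive. Let $\eps_j\to0$, and consider the solutions given by Proposition \ref{approx}.

In the $\xi$-plane we obtain convex domains $\Omega_j$, homeomorphisms $V^j:\ol{\Omega_j}\to\ol{\cD_j}$, and functions $w_j$ with $Dw_j=-V^j$. Condition \eqref{RH} holds on the shock. The shock is the graph of a concave nondecreasing function, with values at most $\sigma_\cN$ and slope at most $\tan\omega$. By Proposition \ref{ell}, for each $\delta>0$ and large $j$, the function $w_j$ solves \eqref{nondiv} where $\ell(V^j)\ge3\delta$, and
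\begin{equation}\label{energy}
\int_{\{\ell(V^j)\ge3\delta\}}|DV^j|^2\,d\xi\le C(\delta).
\end{equation}

\emph{Step 1: The limit domain.} Along a subsequence, $\Omega_j$ converges locally to a convex set $G$. It is bounded by the wall, a segment $[U,P_0]$ of the axis (possibly a point), and a concave nondecreasing graph $\cS$.

By \eqref{pin}, the curve $\Gamma$ contains a point with $\ell=3\delta$. There $M\le1$, so the corresponding shock point is bounded independently of $\delta$ and $j$. It also satisfies $\xi_2\ge\sigma_\cN-C\delta$, by \eqref{RH}. Hence $\cS$ contains a point $\xi^*$ of height $\sigma_\cN$. In particular, $G$ has nonempty interior, and $\cS$ can meet the wall only at $U$. From now on $G$ denotes the open set.

\emph{Step 2: Equicontinuity of $V^j$.} Fix $\xi^0\in\ol G$, with $\xi^0\ne U$ if $P_0=U$. Near $\xi^0$, the boundary $\partial\Omega_j$ is uniformly Lipschitz and consists of at most two adjacent sides. After flattening it, consider the nested discs or half-discs $B_\varrho$ around $\xi^0$, with relative boundaries $C_\varrho$.

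Given $\delta$, take $t<\delta^2$ small. By (F2) and \eqref{energy}, for each large $j$ there is $\varrho\in(t,\sqrt t)$ such that the part of $V^j(C_\varrho)$ in $\{\ell\ge3\delta\}$ has length at most $\delta$. Then $\operatorname{diam}V^j(C_\varrho)\le C\delta$.

The rest of $\partial B_\varrho$ also has an image of diameter at most $C\delta$. Indeed, $V^j$ moves monotonically along a line on the wall and on the axis, and these two lines meet at a fixed angle. On the shock, the polar angle $\theta$ of $V^j$ is monotone, and $|V^j|=\sigma^{-1}(\xi\cdot\nu(\theta))\ge r_0$. On the axis, $\theta$ is constant. So the oscillation of $V^j$ on this boundary arc is controlled by the distance between its two end values and by $\varrho$. Since $V^j$ is a homeomorphism, its oscillation in $B_\varrho$ is at most $C\delta$.

Thus, along a subsequence, $w_j\to w$ and $V^j\to V=-Dw$ locally uniformly in $\ol G$, except at $U$ when $P_0=U$. The limit satisfies the slip conditions. The vector $V/|V|$ is a continuous supporting normal along the convex curve $\cS$, so $\cS$ is $C^1$ and \eqref{RH} holds. We set $w=0$ in $\Lambda\setminus G$.

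If $P_0=U$, then $V$ has limits at $U$ along $\cS$ and along the wall, by monotonicity. By (F2) and \eqref{energy}, there are arcs $G\cap\{|\xi-U|=\varrho_i\}$, with $\varrho_i\to0$, on which the oscillation of $V$ tends to zero. So the two limits agree. The components of $V$ obey the maximum principle between consecutive arcs, since $V$ is a limit of homeomorphisms. Hence $V$ is continuous at $U$. In all cases,
\begin{equation}\label{sub}
w\in C^1(\ol G),\qquad V(\ol G)\subset\cT,\qquad M<1\ \text{ wherever }V\ne V_\cN .
\end{equation}

\emph{Step 3: Regularity.} Near a point of $\ol G\setminus\{U\}$ where $M<1$, the functions $w_j$ solve \eqref{nondiv} with uniform ellipticity for large $j$. Interior estimates and reflection show that $w$ is a smooth solution there, up to the wall and the axis.

Near $\cS$, we take $(\xi_1,w_j)$ as coordinates, as in \cite[\S4.3.1]{BCF1}. This is possible because $\partial_2w_j\le-r_0\cos\omega$. The shock becomes flat, and carries the condition $\sigma(|V|)=\xi\cdot V/|V|$. This condition is uniformly oblique, because $\sigma'>0$. The H\"older gradient estimate for nonlinear oblique problems \cite{LT} and Schauder theory give uniform bounds of all orders. So $w$ and $\cS$ are smooth near such points as well.

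\emph{Step 4: The set where $V=V_\cN$.} Let $z=w-w_\cN$. Integrate $-\partial_2w=V_2\le v$ along vertical segments up to $\cS$. We find that $z\le0$ in $\ol G$, and that $z(\xi)=0$ forces $(\xi_1,\sigma_\cN)\in\cS$. In the latter event,
\[
\sigma_\cN\cos\theta-\xi_1\sin\theta\le\sigma(v/\cos\theta)=\sigma_\cN+O(\theta^2)\qquad\text{for small }\theta>0,
\]
since $s_j(\theta)\le\sigma(v/\cos\theta)$. So $z(\xi)=0$ implies $\xi_1\ge0$.

Next we show that $V(\xi)=V_\cN$ implies $z(\xi)=0$. Let $\xi^j\to\xi$ with $\xi^j\in\Omega_j$. Move vertically down from $V^j(\xi^j)$ until $\Gamma$ is reached, at a point with polar angle $\theta_j$. Then $\theta_j\to0$, and $L_j$ decreases along the way because $\partial_2L_j\ge v$. By convexity, $s_j(\theta_j)\ge\xi^*\cdot\nu(\theta_j)-o(1)\to\sigma_\cN$. Therefore
\[
w(\xi)+\xi\cdot V_\cN\ge\liminf_j R_j(\theta_j)\,s_j(\theta_j)\ge v\sigma_\cN ,
\]
that is, $z(\xi)\ge0$. Conversely, a zero of $z$ in $G$ is a maximum, so $V=V_\cN$ there. Thus
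\[
\cZ:=\{\xi\in G:z=0\}=\{\xi\in G:V=V_\cN\}\subset\{\xi_1\ge0\}.
\]

\emph{Step 5: The sonic arc.} On $\cZ$ we have $M=|\xi-V_\cN|/c_\cN$. By \eqref{sub}, $G\cap\partial\cZ$ lies in the closure of the disc $K=\{|\xi-V_\cN|<c_\cN\}$.

Suppose that it meets $K$. Then some small ball in $G\setminus\cZ$ touches $\cZ$ at a point of $K$. In this ball, $z<0$ solves the uniformly elliptic equation \eqref{nondiv}. Hopf's lemma gives $Dz\ne0$ at the point of contact, which is false. Hence $G\cap\partial\cZ\subset\partial K$.

The convex set $G\cap K$ contains points with $\xi_1<0$, so it does not meet $\cZ$. The set $(G\setminus\ol K)\cap\{\xi_1>0\}$ is connected and unbounded. By \eqref{sub}, $V=V_\cN$ at its distant points, so it lies in $\cZ$. Since $\cS$ has height $\sigma_\cN$ above every point of $\cZ$, it leaves $K$ to the right at $P_2$, and $\cZ=G_\cN$.

Let $\Omega=G\setminus G_\cN$. At a point of $\ol\Omega\setminus\Gso^\cN$, either $V\ne V_\cN$, or $z=0$ and the point lies in $K$. In both cases $M<1$, and Step 3 applies. So $w$ is admissible, and Theorem \ref{t1} is proved. \qed

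\section{Proof of Theorem \ref{t2}}

\subsection{Convexity of the Shock and Its Consequences}

Let $w$ be any admissible solution. Traverse $\Gsh$ starting from $P_2$. Write its normal as $\nu(\Theta)$, with $\Theta$ continuous and $\Theta(P_2)=0$. The direction of motion is $\nu^\perp(\Theta)$.

If the shock is detached, the slip conditions and \eqref{RH} give $V(U)=U$ and $\nu(P_0)=\nu(\omega)$. We then set $\theta_1=\omega$.

If the shock is attached, then $V(U)=(v/\cos\theta_1)\nu(\theta_1)$ for some $\theta_1$ with $|\theta_1|<\pi/2$, and $\sigma(v/\cos\theta_1)=U\cdot\nu(\theta_1)$. Since $\sigma(r)>r$, this gives $\sin\theta_1(a-v\tan\theta_1)>0$. Hence $0<\theta_1<\omega$ and $d(\theta_1)=0$.

In both cases, the theorem of turning tangents, applied to $G\cap\{\xi_1<X\}$ with $X$ large, shows that the final value of $\Theta$ is $\theta_1$. The map $V$ is nonconstant in $\Omega$, because $V(P_0)\ne V_\cN$. By even reflection and elliptic regularity, $w$ is smooth across the open segments of the wall and the axis in $\partial\Omega$. So (F1) applies at those points too.

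\begin{lemma}\label{convex}
The function $\Theta$ is nondecreasing, so that $G$ is convex. Let $s(\theta)$ be the value of $\xi\cdot\nu$ where $\Theta=\theta$, and let $R=\sigma^{-1}(s)$. Then $R<v/\cos\theta$ on $(0,\theta_1)$, and $V$ is a diffeomorphism of $\Omega$ onto
\[
\cD=\{r\nu(\theta):0<\theta<\theta_1,\ R(\theta)<r<v/\cos\theta\}.
\]
It extends smoothly, with nonzero Jacobian, across the open segments of the wall and the axis in $\partial\Omega$.
\end{lemma}

\begin{proof}
\emph{Step 1: $V$ does not vanish.} The curve $V(\partial\Omega)$ consists of $V(\Gsh)$ and of paths in the lines $\R U$ and $\{V_2=v\}$. For winding numbers about points off these lines, we may replace the two paths by segments. The resulting curve avoids $0$, and the polar angle changes by $\theta_1-\theta_1=0$ along it. By (F1), $V(\Omega)$ omits all points near $0$ off the line $\R U$. As $V$ is open, also across the axis, $V\ne0$ in $\ol\Omega$.

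So the polar angle of $V$ has a continuous branch in $\ol\Omega$, which extends $\Theta$. Let $n(r,\theta)\ge0$ be the number of preimages, with multiplicity, of $(r,\theta)\in(0,\infty)\times\R$ under the map $(|V|,\Theta)$.

\emph{Step 2: Counting crossings.} Let $\theta\notin\{0,\theta_1\}$ be a regular value of $\Theta|_{\Gsh}$. Call a point of $\Gsh$ with $\Theta=\theta$ an \emph{up-crossing} if $\Theta$ increases there, and a \emph{down-crossing} otherwise. By (F1), $n(r,\theta)=0$ for small $r$. As $r$ grows, $n$ jumps
\begin{itemize}
\item by $+1$ at the value of $|V|$ at each up-crossing;
\item by $-1$ at the value of $|V|$ at each down-crossing;
\item by $-1$ at $r=v/\cos\theta$, if $0<\theta<\theta_1$.
\end{itemize}

Suppose that $\Theta$ is not nondecreasing. If $\max\Theta>\theta_1$, choose $\theta$ slightly below $\max\Theta$. Otherwise, if $\min\Theta<0$, choose $\theta$ slightly above $\min\Theta$. Otherwise choose $\theta\in(0,\theta_1)$ at which a down-crossing occurs. Sard's theorem allows us to take $\theta$ regular.

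In each case a down-crossing exists. Moreover, every up-crossing is joined to some down-crossing by an arc of $\Gsh$ inside which $0<|\Theta-\theta|<\pi$. The derivative of $\xi\cdot\nu(\theta)$ with respect to arc length is $\sin(\theta-\Theta)$. So $\xi\cdot\nu(\theta)$ is strictly smaller at the down-crossing, whichever of the two comes first. By \eqref{RH}, so is $|V|$. Hence the first jump of $n(\cdot,\theta)$ is negative, which contradicts $n\ge0$.

\emph{Step 3: Univalence.} Now $V(\Gsh)$ is the graph $r=R(\theta)$, $0\le\theta\le\theta_1$. The same count gives $R\le v/\cos\theta$. It also gives $n=1$ in $\cD$, and $n=0$ at generic points outside $\ol\cD$. Since $V$ is open, it maps $\Omega$ bijectively onto $\cD$. By (F1), it is a diffeomorphism. As $\cD$ is then connected, $R<v/\cos\theta$ on $(0,\theta_1)$.

After reflection across the wall or the axis, the two sides are mapped injectively into opposite half-planes. So the local degree is $-1$ on the open segments as well.
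\end{proof}

Since $U\in\ol G$, we have $s\ge U\cdot\nu$. Therefore
\[
d(\theta)>s(\theta)-U\cdot\nu(\theta)\ge0\qquad\text{for }0<\theta<\theta_1 .
\]
If the shock is attached, $\theta_1$ is thus the first zero of $d$. If it is detached, then $d>0$ on $[0,\omega]$. This proves (i)--(iii) of Theorem \ref{t2}. In particular, the angle $\theta_1$ and the type of the shock depend only on the parameters.

In the detached case, $V$ is strictly monotone on $[U,P_0]$, so $R(\omega)<u_\infty$. In both cases $V_2>0$ in $\ol G$, and integration along vertical segments gives $w>0$ in $\ol G\setminus\cS$.

\subsection{Comparison Principle}

Let $\cT_1=\cT\cap\{\theta\le\theta_1\}$. Define $L=w+\xi\cdot V$ in $\ol\cD$, and extend it to $\cT_1$ by
\[
L=r\,s(\theta)\qquad\text{for }r\le R(\theta).
\]
This function is continuous. Indeed, the map $V$ can identify points of $\ol\Omega$ only along sonic arcs and straight pieces of $\Gsh$, and $w+\xi\cdot V$ is constant along those.

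Let $\tau$ be given by $h=L-r^2/2$, and put $w=0$ for $r\le R$. Then \eqref{chi} holds along every ray $0<\theta<\theta_1$, and also along $\theta=\omega$ in the detached case. Since $w>0$ for $r>R$, and $\sigma$ is increasing, we have on these rays
\begin{equation}\label{side}
\tau\ge T(r)\ \text{ for }r\le R,\qquad \tau<T(r)\ \text{ for }r>R .
\end{equation}

Consider two admissible solutions, labeled $(1)$ and $(2)$. Suppose that $u=\tau^{(1)}-\tau^{(2)}$ has a positive maximum in $\cT_1$, and let $\mathcal M$ be the set where it is attained. On the ray $\theta=0$, both solutions have $L=\sigma_\cN r$, so $u=0$. In the attached case, both have $L=U\cdot V$ on the ray $\theta=\theta_1$, so $u=0$ there too.

\emph{Step 1: $\mathcal M$ lies beyond both free boundaries.} At a point of $\mathcal M$ with $r\le R^{(1)}$, \eqref{chi} gives
\[
\partial_ru\ge\chi(r,\tau^{(1)})-\chi(r,\tau^{(2)})>0 .
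\]
This is impossible, since $r<v/\cos\theta$ at such a point. So $r>R^{(1)}$ on $\mathcal M$. Then $\tau^{(2)}<\tau^{(1)}<T$ by \eqref{side}, and hence $r>R^{(2)}$ as well.

\emph{Step 2: $\mathcal M\setminus\{U\}$ is relatively open.} Near each of its points, after reflection if necessary, both functions $\tau^{(i)}$ are smooth solutions of \eqref{hod} with $M<1$. Their difference solves a linear elliptic equation whose zero-order coefficient is $-kf/(c^{(1)}c^{(2)})\le0$. The strong maximum principle applies.

Since $\cT_1\setminus\{U\}$ is connected and $u$ vanishes somewhere in it, $\mathcal M\setminus\{U\}$ is empty. In the attached case $U\notin\cT_1$, and we have a contradiction.

\emph{Step 3: The tip.} It remains to exclude $\mathcal M=\{U\}$ in the detached case. Both functions $\tau^{(i)}$ are $C^1$ up to $U$, with $D\tau^{(i)}(U)=0$. Fix a small $\varrho>0$. For small $\eta>0$, consider
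\[
u_\eta(V)=\tau^{(1)}(V)-\tau^{(2)}(V-\eta U)\qquad\text{in }\cT\cap\{|V-U|\le\varrho\}.
\]
The translate of $\tau^{(2)}$ solves \eqref{hod} and satisfies the Neumann condition on $\{\theta=\omega\}$. On $\{V_2=v\}$, its outer derivative is $(\xi_2-v+\eta v)/c>0$. At $U$, its derivative in the direction of $U$ is positive, because $\xi\cdot U\ge|U|^2$ on the axis.

So $u_\eta$ has no maximum on $\{V_2=v\}$ inside the circle $|V-U|=\varrho$, the point $U$ included. By the strong maximum principle, its positive maximum is attained on that circle. Letting $\eta\to0$, we find a point of $\mathcal M$ on the circle, which is a contradiction.

\smallskip
Thus $\tau^{(1)}\le\tau^{(2)}$, and equality follows by symmetry. The two solutions have the same $L$ and, by \eqref{side}, the same $\cD$. Hence they have the same region $\Omega=DL(\cD)$, and the same function $w=L-V\cdot DL$ in it. They also have the same uniform states outside $\Omega$. This completes the proof of Theorem \ref{t2}. \qed

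\end{document}
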